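\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\symp}{\mathfrak{sp}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Or}{\mathrm O}
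\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\red}{/\!\!/\!\!/}

\title{Adjoint Orbits that are Birationally Cotangent Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-4em}

\begin{abstract}
We determine which adjoint orbits of a complex classical Lie algebra are birationally symplectomorphic to a cotangent bundle. They are exactly the orbits with rational Darboux coordinates, and they are described by a condition on the Jordan blocks with eigenvalue zero. The condition first fails in $\symp_{10}$ and $\so_{16}$. We also find orbits in types $F_4$ and $E_8$ that are not birationally cotangent bundles. The birational maps are not required to respect any group action or grading.
\end{abstract}

\section{Introduction.}

Let $\g$ be a complex semisimple Lie algebra with Killing form $(\ ,\ )$. Every adjoint orbit $\OO\subset\g$ carries the Kirillov--Kostant symplectic form
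\[
    \omega_x([\xi,x],[\eta,x])=(x,[\xi,\eta]).
\]
We write $Y\sim Y'$ if two symplectic varieties have symplectomorphic dense open subsets. We call $Y$ \emph{birationally cotangent} if $Y\sim T^*X$ for some smooth variety $X$. We say that $Y$ has \emph{Darboux coordinates} if one can take $X=\A^n$. This means that $\C(Y)=\C(p_1,q_1,\ldots,p_n,q_n)$ and $\omega=\sum dp_i\wedge dq_i$.

For example, a nonzero orbit in $\mathfrak{sl}_2$ consists of the nonzero matrices $\left(\begin{smallmatrix}a&b\\ c&-a\end{smallmatrix}\right)$ with a given value of $a^2+bc$. Its symplectic form is a multiple of $d(a/b)\wedge db$, so it has Darboux coordinates.

Realizing an orbit as a cotangent bundle is the classical counterpart of realizing a quotient of $U(\g)$ by differential operators, as in \cite{LSS}. Fu and Liu \cite{FuLiu} showed that many nilpotent orbit closures are affinizations of cotangent bundles. Jia \cite{Jia} showed that the minimal orbit closures of types $G_2$, $F_4$, $E_8$ do not arise in this way from smooth quasi-affine varieties. His obstruction disappears once a divisor is removed, because Joseph's realization \cite{Joseph} gives Darboux coordinates on every minimal orbit. This leaves the birational problem.

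\begin{center}
{\setlength{\fboxsep}{8pt}
\fbox{\begin{minipage}{0.8\textwidth}
\centering
Which adjoint orbits are birationally cotangent?
\end{minipage}}}
\end{center}

Many positive answers are known. Semisimple orbits are twisted cotangent bundles of flag varieties. Babich constructed Darboux coordinates on the orbits of $\mathfrak{gl}_N$, and on the orbits of $\so_N$ and $\symp_N$ without nontrivial Jordan blocks of eigenvalue zero \cite{Babich10,Babich15}. We know of no earlier negative answer. The negative results \cite{CKPR,Premet10} around the Gelfand--Kirillov conjecture concern the generic orbit over the field $\C(\g)^G$, rather than a single complex orbit.

We answer the question for all classical Lie algebras. Let $x\in\so_N$ or $x\in\symp_N$. Form the Young diagram whose rows are the sizes of the Jordan blocks of $x$ with eigenvalue $0$. Delete pairs of equal columns as long as possible. We call the remaining diagram the \emph{core} of $x$, and we denote its columns by
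\[
    c_1>c_2>\cdots>c_\ell>0.
\]

\begin{theorem}\label{main}
Let $\OO$ be the adjoint orbit of an element $x$ of a classical Lie algebra $\g$. The following are equivalent.
\begin{enumerate}
\item[(1)] $\OO$ is birationally cotangent.
\item[(2)] $\OO$ has Darboux coordinates.
\item[(3)] One of the following holds:
\[
\begin{array}{c|l}
\g&\text{condition on the core of }x\\ \hline
\mathfrak{sl}_N&\text{none}\\
\symp_N\text{ or }\so_N&\ell\le2\\
\so_N&\ell=3\text{ and }c_1-c_2-c_3\ge-2\\
\so_N&\ell=4\text{ and }c_1-c_2-c_3+c_4=\pm2.
\end{array}
\]
\end{enumerate}
\end{theorem}

For a nilpotent orbit of $\symp_N$, the condition says that no even part of the partition lies between two odd parts. The smallest failures are
\[
    (3,3,2,1,1)\text{ in }\symp_{10},\qquad
    (4,4,3,2,2,1)\text{ in }\so_{16},\qquad
    (3,3,3,3,2,2,1)\text{ in }\so_{17}.
\]
Thus all orbits of $\symp_N$ have Darboux coordinates exactly when $N\le8$, and all orbits of $\so_N$ have them exactly when $N\le15$.

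We do not obtain a classification in the exceptional types, but Theorem~\ref{exceptional} gives failures in $F_4$ and $E_8$. Theorem~\ref{quantum} shows that if a nilpotent orbit fails, then none of its quantizations is birationally a ring of differential operators. This differs from Premet's counterexample \cite{Premet11} to Joseph's conjecture on Goldie fields, which is attached to an orbit that has Darboux coordinates.

The obstruction is arithmetic. If $\OO$ is birationally cotangent, then so are its transversal slices over every field $k\supset\C$ (Section~\ref{slices}). These slices can be twisted by generic quadratic forms. Karpenko's incompressibility theorem and a parity argument rule out the twisted slices that we need (Section~\ref{forms}). The remaining orbits have Darboux coordinates (Section~\ref{coordinates}).

Several ideas come from elsewhere. Passing to leading terms of locally nilpotent derivations is Makar-Limanov's method \cite{ML}. Valuations are used to distinguish Poisson fields in \cite{GZ}. Generic torsors enter the Gelfand--Kirillov problem in \cite{AOV,CKPR}. Our way of discarding divisors in Section~\ref{forms} is in the spirit of Vishik's isotropic motives \cite{Vishik}.

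\section{Cotangent fields and leading terms.}\label{fields}

All fields contain $\C$. A \emph{symplectic field} over $k$ is a finitely generated extension $L/k$ with a closed nondegenerate form $\omega\in\Omega^2_{L/k}$. For $a\in L$, the derivation $\{a,\cdot\}$ is the one whose contraction with $\omega$ is $da$.

\begin{definition}
A symplectic field $L$ is \emph{cotangent} if it is isomorphic to $k(T^*X)$ for a smooth integral $k$-variety $X$. We then write $L=F(p_1,\ldots,p_n)$, where $F=k(X)$ is the \emph{base} and the $p_i$ are linear coordinates on the fibers.
\end{definition}

The elements $f\in F$ Poisson commute, and each $\{f,\cdot\}$ is locally nilpotent on $F[p_1,\ldots,p_n]$. These properties have a converse.

\begin{lemma}\label{criterion}
Let $L$ be a symplectic field of transcendence degree $2n$ with $\omega$ exact. Let $q_1,\ldots,q_n\in L$ be algebraically independent and Poisson commuting. Suppose that the $\partial_i=\{q_i,\cdot\}$ restrict to locally nilpotent derivations of a subalgebra $A$ with $\Frac A=L$. Then $L$ is cotangent with base $F=\bigcap_i\ker\partial_i$.
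\end{lemma}
\begin{proof}
The $\partial_i$ commute and are linearly independent over $L$. Replace $A$ by $FA$. Suppose that we have a basis $\partial_1',\ldots,\partial_n'$ of $\sum F\partial_i$ and elements $p_1,\ldots,p_s\in A$ with $\partial_i'p_j=\delta_{ij}$. Taylor's formula gives $A=A'[p_1,\ldots,p_s]$, where $A'$ is the common kernel of $\partial'_1,\ldots,\partial'_s$ in $A$.

If $s<n$, then $A'\ne F$, because $\partial_n'\neq0$. Differentiating an element of $A'\setminus F$ repeatedly, we reach $p_{s+1}\in A'\setminus F$ whose derivatives all lie in $F$. After a linear change of $\partial'_{s+1},\ldots,\partial'_n$, we can increase $s$. Thus $A=F[p_1,\ldots,p_n]$, and we may arrange that $\partial_ip_j=\delta_{ij}$.

The closed form $\beta=\omega-\sum dp_i\wedge dq_i$ has zero contraction with every $\partial_i$. Hence $\beta\in\Omega^2_{F/k}$. It has a primitive over $L$. Specializing the $p_i$ to general constants gives a primitive $\sum f_i\,dq_i$ over $F$. Then $\omega=\sum d(p_i+f_i)\wedge dq_i$.
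\end{proof}

In the next lemma, $\tau$ is treated as a constant when we differentiate.

\begin{lemma}\label{leading}
Let $(L,\omega)$ and $(L_0,\omega_0)$ be symplectic fields of transcendence degree $2n$, with $\omega_0$ exact. Let $L\subset L_0((\tau))$ be a $k$-embedding under which
\[
    \omega=\tau^d\omega_0+O(\tau^{d+1}).
\]
Write $\bar a\in L_0$ for the leading coefficient of $a\in L^\times$, and suppose that these coefficients generate $L_0$. If $L=F(p_1,\ldots,p_n)$ is cotangent, then so is $L_0$.

More precisely, let $\bar F=\{\bar f:f\in F^\times\}$, and let $\bar A$ be the span of the leading coefficients of $F[p_1,\ldots,p_n]$. Then $\bar A$ is an algebra with fraction field $L_0$. The group $\bar F$ is Poisson commutative, contains $n$ algebraically independent elements, and acts on $\bar A$ by locally nilpotent derivations.
\end{lemma}
\begin{proof}
We have $\overline{ab}=\bar a\bar b$, so $\bar A$ is an algebra and $\Frac\bar A=L_0$. The Poisson bivector of $\omega$ is $\tau^{-d}$ times that of $\omega_0$, plus higher terms. Hence $\{\bar a,\bar b\}$ is either zero or the leading coefficient of $\{a,b\}$. This gives the commutativity and the local nilpotence.

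Suppose that $\bar a_1,\ldots,\bar a_s$ are algebraically independent over $k(\bar F)$. Then $a_1,\ldots,a_s$ are algebraically independent over $F$, as one sees from the lowest terms of a relation. So $s\le n$, and $\trdeg_kk(\bar F)\ge n$. Lemma~\ref{criterion} now applies.
\end{proof}

\begin{proposition}[Cancellation]\label{cancel}
Let $Y$ be an integral symplectic $k$-variety whose form is exact. If $Y\times T^*\A^s$ is birationally cotangent over $k$, then so is $Y$.
\end{proposition}
\begin{proof}
We may assume that $s=1$. Put $\dim Y=2n$ and $K=k(Y)$. The function field of the product is $K(\mu,z)$, with form $\omega+d\mu\wedge dz/z$. Apply Lemma~\ref{leading} to the substitution $z\mapsto\tau z$. Every leading coefficient is homogeneous in $z$, and the bracket respects the degree in $z$. The group $\bar F$ contains algebraically independent elements $f_0,\ldots,f_n$.

Suppose that all $f_i$ have degree zero. Take a homogeneous element of $\bar A$ of nonzero degree, and apply the $\{f_i,\cdot\}$ as long as the result is nonzero. We obtain an element of nonzero degree that commutes with all $f_i$. This gives $n+2$ independent commuting elements in dimension $2n+2$, which is impossible.

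So we may assume that $j=\deg f_0\neq0$, and then that $j>0$. The elements
\[
    q_i=f_i^jf_0^{-\deg f_i},\qquad1\le i\le n,
\]
lie in $\bar F\cap K(\mu)$ and are algebraically independent over $k$. They commute with $f_0$, while $\mu$ does not. Hence they are algebraically independent over $k(\mu)$.

Every nonzero element of $K(\mu)$ is a ratio $a/b$ of homogeneous elements of $\bar A$ of the same degree $r$. Multiplying both by $b^{j-1}f_0^{-r}$, we see that the degree-zero part of $\bar A$ has fraction field $K(\mu)$. By Lemma~\ref{criterion}, $K(\mu)$ is cotangent over $k(\mu)$. Spread out this birational symplectomorphism over an open subset of the $\mu$-line, and restrict it to a general $k$-point.
\end{proof}

\section{Slices over non-closed fields.}\label{slices}

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\g_k=\g\otimes_\C k$. Its \emph{Slodowy slice} is $S=e+\ker(\ad f)$. Let $\gamma$ be the cocharacter defined by $h$. The Kazhdan action
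\[
    \tau\cdot s=\tau^2\Ad(\gamma(\tau)^{-1})s
\]
contracts $S$ to $e$, with all weights at least $2$. For a nilpotent orbit $\OO\subset\g$, the intersection $\OO_k\cap S$ is transversal and is a symplectic subvariety of $\OO_k$ \cite[\S\S2--3]{GG}. Its form has weight $2$, so it is exact.

\begin{proposition}\label{slice}
Let $\OO$ be a nilpotent orbit that is birationally cotangent over $\C$. Then, for every $k$ and every triple in $\g_k$, each irreducible component $Y$ of $\OO_k\cap S$ is birationally cotangent over $k$.
\end{proposition}
\begin{proof}
Put $\mathfrak m=[f,\g_k]$. It is a complement to $\ker(\ad e)$, so $\omega_{\mathfrak m}(u,u')=(e,[u,u'])$ is a symplectic form on it. Transversality gives $\dim\mathfrak m+\dim Y=\dim\OO$. Let $(u,s)$ be the generic point of $\mathfrak m\times Y$, and let $L_0$ be its function field. Consider the point
\[
    x=\exp(\tau\ad u)(\tau\cdot s)\in\OO\bigl(L_0((\tau))\bigr).
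\]

Under the action map $(g,s)\mapsto\Ad(g)s$, the form $\omega$ pulls back to
\[
    \omega_Y+\tfrac12(s,[\vartheta,\vartheta])\pm(\vartheta\wedge ds),
    \qquad\vartheta=g^{-1}dg.
\]
In our case $\vartheta=\tau\,du+O(\tau^2)$ and $\tau\cdot s=e+O(\tau^2)$. Hence
\[
    x^*\omega=\tau^2(\omega_Y+\omega_{\mathfrak m})+O(\tau^3).
\]
This form has rank $\dim\OO$. So $x$ lies over the generic point of $\OO_k$, and it defines an embedding $k(\OO)\subset L_0((\tau))$.

The map $(u,s)\mapsto\exp(\ad u)s$ identifies the formal neighborhood of $(0,e)$ in $\mathfrak m\times S$ with that of $e$ in $\g_k$. Thus each homogeneous linear coordinate on $\mathfrak m\times S$ can be approximated to any order by a polynomial on $\g_k$. If the coordinate is nonzero on $\mathfrak m\times Y$, it is therefore a leading coefficient. These coordinates generate $L_0$. By Lemma~\ref{leading}, $\mathfrak m\times Y$ is birationally cotangent. Now use Proposition~\ref{cancel}.
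\end{proof}

We next find some slices for $\g=\symp_N$ and $\g=\so_N$. Let $\OO_\lambda$ be a nilpotent orbit with partition $\lambda$. The two orbits of a very even partition are isomorphic, and we do not distinguish them. Let $c_j$ be the columns of $\lambda$, and let $m_j=c_j-c_{j+1}$ be the multiplicity of the part $j$. By \cite[\S6.1]{CM},
\begin{equation}\label{dimension}
    \dim\OO_\lambda=\dim\g-\tfrac12\Bigl(\sum_jc_j^2\pm\sum_{j\text{ odd}}m_j\Bigr),
\end{equation}
with $+$ for $\symp_N$ and $-$ for $\so_N$.

Let $J_j$ be the irreducible $\mathfrak{sl}_2$-module of dimension $j$, with an invariant form defined over $\C$. Let $\lambda'$ be another partition for $\g$, with multiplicities $m_j'$. Put
\[
    V=\bigoplus_jJ_j\otimes W_j,
\]
where $W_j$ is a $k$-space of dimension $m_j'$ with a nondegenerate form $\psi_j$. This form is symmetric for even $j$ in the symplectic case and for odd $j$ in the orthogonal case. Otherwise it is alternating. We obtain a triple of type $\lambda'$ in the isometry algebra of $V$, and it commutes with the isometries of the $\psi_j$.

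In the symplectic case, this algebra is always $\g_k$. In the orthogonal case, it is isomorphic to $\g_k$ provided that
\begin{equation}\label{split}
    \psi_1\perp\psi_3\perp\psi_5\perp\cdots\quad\text{has anisotropic part of dimension at most }1.
\end{equation}

For vectors in a quadratic space, put $(u\wedge v)z=(v,z)u-(u,z)v$. For a form $\varphi$ of dimension $m$, define two nilpotent orbits in $\so(\varphi)$:
\[
\begin{aligned}
    \OO_1(\varphi)&=\{u\wedge v\ne0:(u,u)=(u,v)=0,\ (v,v)\ne0\},\\
    \OO_2(\varphi)&=\{u\wedge v\ne0:(u,u)=(u,v)=(v,v)=0\}.
\end{aligned}
\]
They have Jordan types $(3,1^{m-3})$ and $(2^2,1^{m-4})$, and dimensions $2m-4$ and $2m-6$. A point of $\OO_i(\varphi)$ determines an isotropic subspace of dimension $i$, namely $\langle u\rangle$ or $\langle u,v\rangle$. On both orbits, $\theta=(v,du)$ is a well-defined $1$-form, and $\omega$ is a constant multiple of $d\theta$.

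For $x\in\OO_1(\varphi)$, the symmetric operator $x^2$ has rank one. We define a double cover of $\OO_1(\varphi)\times\OO_1(\varphi')$ by
\[
    \OO_1(\varphi,\varphi')=\{(x,x',w\otimes w'):x^2=w\otimes w,\ x'^2=w'\otimes w'\}.
\]
Here $w,w'$ are taken over $\bar k$, and the variety is defined over $k$. On a product of two orbits, and on this cover, we allow any symplectic form $\kappa\,d\theta+\kappa'd\theta'$ with nonzero constants $\kappa,\kappa'$.

\begin{lemma}\label{table}
Let $\lambda$ have $\ell$ columns, all distinct. In each row below, form $\lambda'$ by the indicated replacement of parts. Then, for the triple above, $(\OO_\lambda)_k\cap S$ has a component birationally symplectomorphic to $Y$.
\[
\begin{array}{c|l|l|l}
&\text{hypothesis}&\text{replacement}&Y\\ \hline
\mathrm{(a)}&\symp_N,\ \ell\ge3&(3^2,1^2)\to(2^4)&\OO_2(\psi_2)\\
\mathrm{(b)}&\so_N,\ \ell\ge2&(2^2)\to(1^4)&\OO_2(\psi_1)\\
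\mathrm{(c)}&\so_N,\ \ell\ge4&(4^2,2^2)\to(3^4)&\OO_2(\psi_3)\\
\mathrm{(d)}&\so_N,\ \ell\ge4,\ m_2\ge4&(4^2,2^4)\to(3^4,1^4)&\OO_2(\psi_3)\times\OO_2(\psi_1)\\
\mathrm{(e)}&\so_N,\ \ell\ge4,\ m_2=2&(4^2,2^2)\to(3^3,1^3)&\OO_1(\psi_3,\psi_1)
\end{array}
\]
\end{lemma}
\begin{proof}
The replaced parts exist, since $m_1,\ldots,m_\ell$ are positive and the relevant ones are even. By \eqref{dimension}, the codimensions of $\OO_{\lambda'}$ in $\overline{\OO}_\lambda$ are
\[
    2m_2+2,\quad2m_1+2,\quad2m_3+2,\quad2m_1+2m_3+4,\quad2m_1+2m_3+4.
\]
They equal $\dim Y$. So it suffices to embed $Y$ in $(\OO_\lambda)_k\cap S$, equivariantly for the centralizer $\mathfrak c$ of the triple and compatibly with the projection to $\mathfrak c$. That projection is the moment map, and $\mathfrak c$ acts locally transitively on $Y$, so the symplectic form is then as stated.

In (a)--(d), use $x\mapsto e+x$. The Jordan type is $\lambda$ because $J_j\otimes J_2=J_{j+1}\oplus J_{j-1}$.

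For (e), choose a basis of $J_3$ with $e:v_0\mapsto v_1\mapsto v_2$ and $(v_0,v_2)=1$. Let $f_0:v_2\mapsto v_1\mapsto v_0\mapsto0$, which is a multiple of $f$. Send $(x,x',w\otimes w')$ to
\[
    y=e+1\otimes x+x'-3f_0\otimes x^2+3(v_0\otimes w)\wedge w'\in S.
\]
We compute the Jordan type of $y$ over $\bar k$. Choose Jordan chains $w_0,w_1,w_2=w$ for $x$ and $w'_0,w'_1,w'_2=w'$ for $x'$. Write $[ij]=v_i\otimes w_j$. The twelve vectors $[ij]$, $w_j'$ span a nondegenerate subspace, and $y=e$ on its orthogonal complement.

On this subspace, put $\deg[ij]=i+j$ and $\deg w_j'=j+1$. Then $y$ has degree one, and the graded pieces have dimensions $1,3,4,3,1$. We have $y[00]=[10]+[01]$ and
\[
\begin{aligned}
    y[10]&=[20]+[11]-3[02],&y^2[10]&=2[21]-5[12]-3w_2',\\
    y[01]&=[11]+[02],&y^2[01]&=[21]+2[12],\\
    yw_0'&=w_1'+3[02],&y^2w_0'&=w_2'+3[12].
\end{aligned}
\]
Thus $y$ is injective in degrees $0$ and $1$, so $\rk y=8$ by duality. The relation $y^2[10]=2y^2[01]-3y^2w_0'$ gives $\rk y^2\le4$. Finally, $y^3[00]=3([21]-[12]-w_2')\ne0$ and $y^4[00]=0$. Even parts have even multiplicity, so the Jordan type on this subspace is $(4^2,2^2)$.
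\end{proof}

\section{Generic quadratic forms.}\label{forms}

We use the following incompressibility theorem.

\begin{theorem}[Karpenko \cite{Karpenko}]\label{karpenko}
Let $\varphi$ be a nondegenerate quadratic form over a field $k_0$, and let $Z$ be the variety of its isotropic subspaces of dimension $i$, where $1\le i<\frac12\dim\varphi$. Suppose that $2^i$ divides the degree of every closed point of $Z$, and that $\varphi$ has Witt index $i$ over $k_0(Z)$. Then every point of $Z$ over an odd-degree extension of $k_0(Z)$ lies over the generic point of $Z$.
\end{theorem}

In the rest of this section, $i\in\{1,2\}$ and $m\ge i+3$. We take
\[
    k_0=\C(t_1,\ldots,t_m),\qquad\varphi=\langle t_1,\ldots,t_m\rangle,\qquad k=k_0(t).
\]

The hypotheses of Theorem~\ref{karpenko} hold for $\varphi$. Indeed, give $k_0$ the monomial valuation with value group $\mathbb Z^m$. If $Z$ has a point over a finite extension, then $i$ disjoint products $t_at_b$ have even value for each extension of this valuation. So every ramification index is divisible by $2^i$, and hence so is the degree. Also, $k_0(Z)$ has a place to $k_0(\sqrt{t_1t_2},\ldots,\sqrt{t_{2i-1}t_{2i}})$, where the Witt index is exactly $i$.

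Let $\Omega$ be the fixed field of a Sylow $2$-subgroup of the absolute Galois group of $k_0(Z)$. Every polynomial of odd degree over $\Omega$ has a root. Every $\Omega$-point of $Z$ is generic over $k_0$. By Springer's theorem, $\varphi$ has Witt index $i$ over $\Omega$.

\begin{definition}
A field $K\supset k$ is \emph{large} if it has a valuation $\nu$, trivial on $k_0$, such that $\nu(t)>0$, $\nu(t)\notin2\nu(K^\times)$, and the residue field embeds in $\Omega$ over $k_0$.
\end{definition}

\begin{lemma}\label{large}
The field $k(Z)$ is large. Subfields containing $k$ and odd-degree extensions of large fields are large. A field is large if it has a valuation, trivial on $k$, with large residue field. In particular, the function field of an integral $k$-variety with a smooth point over a large field is large.
\end{lemma}
\begin{proof}
For $k(Z)$, use the $t$-adic valuation. For a subfield, restrict $\nu$. In residue characteristic zero, the degree of a finite extension is $\sum e_jf_j$. So in odd degree some extension of $\nu$ has odd ramification index and odd residue degree, and this one works. The third assertion follows by composing valuations. Finally, a regular system of parameters at a smooth point defines a valuation with the same residue field as the point.
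\end{proof}

Put $\varphi_1=\varphi$, and let $\varphi_2$ be either $\varphi$ or $\varphi\perp\langle t\rangle$. Let $a,a'$ be the first two basis vectors. Define
\[
    \chi(x)=(x^2a,a)\ \text{ if }i=1,\qquad\chi(x)=(xa,a')\ \text{ if }i=2.
\]
For $i=1$, we have $\chi(u\wedge v)=-(u,a)^2(v,v)$.

\begin{lemma}\label{points}
Let $K$ be large. For $j=1,2$, let $x_j$ be a nonzero $K$-point of the closure of $\OO_i(\varphi_j)$.
\begin{enumerate}
\item[(1)] We have $x_j\in\OO_i(\varphi_j)$ and $\chi(x_j)\ne0$. The field of definition of the isotropic subspace of $x_j$ has transcendence degree at least $\dim Z$ over $k$.
\item[(2)] If $i=2$, or if $\chi(x_1)\chi(x_2)$ is a square in $K$, then $x_j^*\theta\ne0$ in $\Omega^1_{K/k}$ for both $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $P$ be an isotropic subspace for $\varphi_j$ over $K$. Write its vectors as $(u_0,z)$ with $u_0\in K^m$, where $z=0$ if $\varphi_j=\varphi$. The projection $P\to K^m$ is injective. If $u_0$ is integral for $\nu$, then $\varphi(u_0)=-tz^2$ lies in the maximal ideal, since $\nu(tz^2)\neq0$. Hence the image of $P$ reduces to an isotropic subspace $\bar P\subset\Omega^m$ of the same dimension.

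Therefore $\dim P\le i$. This excludes $x_j\in\OO_2(\varphi_j)$ when $i=1$. If $\dim P=i$, then $\bar P$ is a generic point of $Z$. Its Pl\"ucker coordinates are nonzero, so $\chi(x_j)\ne0$. Elements whose residues are algebraically independent over $k_0$ are algebraically independent over $k$. This gives the bound.

(2) Write $x_j=u_j\wedge v_j$. Let $i=2$. Then $\theta$ defines a contact structure on the variety of isotropic planes of $\varphi_j$, whose dimension is at most $2m-5$. A subvariety on which $\theta$ vanishes has dimension at most $m-3$. But $\dim Z=2m-7>m-3$, so (1) applies.

Let $i=1$. Then $v_j$ is a nonzero covector on the quadric at $[u_j]$. So $x_j^*\theta\neq0$ whenever $[u_j]$ is the generic point. By (1), the only other case is $j=2$, $\varphi_2=\varphi\perp\langle t\rangle$, and $\trdeg_kk([u_2])=m-2$. Suppose that $x_2^*\theta=0$ in this case.

Normalize $u_2=(1,y_1,\ldots,y_{m-1},z)$. The field $k(u_2)$ is finite over $k_0(y_1,\ldots,y_{m-2})(t)$, on which $\nu$ is $t$-adic. Puiseux expansion in $t$ shows that the derivations $\partial_s=\partial/\partial y_s$, $s\le m-2$, do not decrease $\nu$ on $k(u_2)$. So the Gram determinant of the vectors $\partial_su_2$ reduces to the corresponding determinant at the generic point of $Z$, and it is a unit.

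These vectors are orthogonal to $v_2$, because $x_2^*\theta=0$. Together with $v_2$, they form a basis of $u_2^\perp/u_2$. This space has discriminant $t\,t_1\cdots t_m$. Hence
\[
    \nu\bigl((v_2,v_2)\bigr)\equiv\nu(t)\pmod{2\nu(K^\times)}.
\]
On the other hand, we can rescale $u_1,v_1$ and change $v_1$ modulo $u_1$ so that their reductions are independent. Since $\varphi$ has no isotropic plane over $\Omega$, the value $(v_1,v_1)$ is then a unit. Thus $\nu(\chi(x_1)\chi(x_2))\notin2\nu(K^\times)$, contrary to the hypothesis.
\end{proof}

\begin{proposition}\label{onefactor}
For $m\ge5$, the variety $\OO_2(\varphi)$ is not birationally cotangent over $k$.
\end{proposition}
\begin{proof}
Take $i=2$. The variety has a smooth $k(Z)$-point, so its function field is large. Suppose that this field is $F(p_1,\ldots,p_{m-3})$. Then $F$ is large, and specializing the $p_s$ gives an $F$-point of $\OO_2(\varphi)$. Lemma~\ref{points} gives $m-3=\trdeg_kF\ge2m-7$, which is false.
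\end{proof}

For two factors this dimension count fails, because they can be compressed to the diagonal. We use parity instead.

\begin{proposition}\label{twofactors}
The varieties $\OO_1(\varphi_1,\varphi_2)$ for $m\ge4$, and $\OO_2(\varphi_1)\times\OO_2(\varphi_2)$ for $m\ge5$, are not birationally cotangent over $k$.
\end{proposition}
\begin{proof}
Take $i=1$ and $i=2$, respectively. For $i=1$, the function $\chi$ is not a square over $\bar k$, so the double cover is irreducible. Let $L$ be the function field, and let $x_1,x_2$ be the two components of the generic point. There is $\delta\in L$ with
\[
    \delta^2=\chi(x_1)\chi(x_2)\ \text{ if }i=1,\qquad\delta=\chi(x_1)\chi(x_2)\ \text{ if }i=2.
\]
We call a valuation of $L$ \emph{large} if it is trivial on $k$, has value group $\mathbb Z$, and has a large residue field. Suppose that $L=k(T^*X)=F(p_1,\ldots,p_n)$.

\smallskip
\emph{Step 1. Some large valuation $w_0$ has $w_0(\delta)=1$.}
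There is a smooth $k(Z)$-point with $x_1=x_2$, so $L$ is large. Scaling $x_1$ defines a $\Gm$-action for which $\delta$ has weight one. Thus $L=L^{\Gm}(\delta)$. The $\delta$-adic valuation has residue field $L^{\Gm}\subset L$.

\smallskip
\emph{Step 2. If the valuation $w$ of a prime divisor of $T^*X$ is large, then $w(\delta)$ is even.}
Let $\pi$ be a uniformizer and $K$ the residue field. Write $x_j=\pi^{r_j}y_j$, with $y_j$ integral and of nonzero reduction $\bar y_j$. By Lemma~\ref{points}(1), $\bar y_j\in\OO_i(\varphi_j)$ and $\chi(y_j)$ is a unit. Hence $w(\delta)=r_1+r_2$, and $\chi(\bar y_1)\chi(\bar y_2)$ is a square if $i=1$. The forms $\eta_j=y_j^*\theta$ are regular along the divisor, and
\[
    \omega=\kappa_1\,d(\pi^{r_1}\eta_1)+\kappa_2\,d(\pi^{r_2}\eta_2).
\]
By Lemma~\ref{points}(2), $d\pi\wedge\eta_j$ is nonzero modulo $\pi$.

Suppose that $r_1<r_2$. If $r_1<0$, then $\omega$ has a pole with leading term $\kappa_1r_1\pi^{r_1-1}d\pi\wedge\eta_1$. If $r_1\ge0$, then $r_2\geq1$, and the second summand has rank at most $2$ modulo $\pi$. The first has rank at most $\dim\OO_i(\varphi_1)$. Since $\dim\OO_i(\varphi_2)\ge4$, the form $\omega$ degenerates along the divisor. Neither can happen on $T^*X$. The case $r_2<r_1$ is symmetric. So $r_1=r_2$.

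\smallskip
\emph{Step 3. There is $\delta_0\in F$ with $w(\delta)\equiv w(\delta_0)\pmod2$ for every large valuation $w$.}
After a linear change of the $p_s$, write
\[
    \delta=\delta_0\prod P^{a_P},\qquad\delta_0\in F,
\]
with distinct irreducible $P\in F[p_1,\ldots,p_n]$ that are monic in $p_1$. Let $a_P$ be odd. By Step 2, the function field $K_P$ of the divisor $P=0$ is not large.

The field $L'=L[c]/(P(c,p_2,\ldots,p_n))$ contains $K_P$, and $P=N_{L'/L}(p_1-c)$. Let $w$ be large, and let $w'$ run over its normalized extensions to $L'$, with residue degrees $f(w')$. Then
\[
    w(P)=\sum_{w'}f(w')\,w'(p_1-c).
\]
If some $f(w')$ were odd, Lemma~\ref{large} would show in turn that the residue field of $w'$, the field $L'$, and $K_P$ are large. So all $f(w')$ are even, and $w(P)$ is even.

\smallskip
\emph{Step 4.}
The symplectic field $L$ depends only on $F$. So we may choose $X$ smooth and projective, such that the components of $\operatorname{div}(\delta_0)$ are smooth. By Steps 1 and 3, $w_0(\delta_0)$ is odd. Hence the center of $w_0$ on $X$ lies on a component $D$ of odd multiplicity. This center is a smooth point of $D$ over a large field. Therefore $k(D)$ is large, and so is the valuation $w$ of the divisor $T^*X|_D$. By Step 3, $w(\delta)$ is odd. This contradicts Step 2.
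\end{proof}

\section{Darboux coordinates and the classification.}\label{coordinates}

For a subgroup $K\subset H$ and a Hamiltonian $K$-variety $M$, put $\Ind_K^HM=(T^*H\times M)\red K$. We use the standard properties of this symplectic induction. It can be done in stages. If $M'$ is a Hamiltonian $H$-variety, then
\[
    (\Ind_K^HM)\times M'=\Ind_K^H(M\times M'),\qquad(\Ind_K^HM)\red H=M\red K.
\]
If a subgroup $H'\subset H$ has a free open orbit through the base point of $H/K$, then $\Ind_K^HM$ restricts to $T^*H'\times M$ over this orbit.

The next lemma is the familiar birational induction of orbits.

\begin{lemma}\label{core}
Every adjoint orbit of $\mathfrak{gl}_N$ has Darboux coordinates. If $\OO$ is an orbit of $\symp_N$ or $\so_N$ with core $\lambda$, then $\OO\sim T^*\A^s\times\OO_\lambda$ for some $s$.
\end{lemma}
\begin{proof}
Let $G$ be the general linear group or the full isometry group. Let $P$ be the stabilizer of a flag, with Lie algebra $\mathfrak l\oplus\mathfrak n$, and let $\OO'\subset\mathfrak l$ be an orbit. Suppose that $x\in\OO\cap(\OO'+\mathfrak n)$, that $G_x\subset P$, and that $\dim\OO=\dim\OO'+2\dim\mathfrak n$. Then the moment map of $\Ind_P^G\OO'=G\times^P(\OO'+\mathfrak n)$ identifies an open orbit with $\OO$. Restriction to the big cell gives $\OO\sim T^*\A^{\dim\mathfrak n}\times\OO'$.

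First let $\mathfrak l$ be the centralizer of the semisimple part of $x$. This reduces us to nilpotent $x$. For $\mathfrak{gl}_N$, take the flag $(\ker x^j)_j$ and $\OO'=0$. In the other cases, suppose that the partition $\mu$ of $x$ has two columns of length $c$. The subspace $I=\ker x\cap\im x^{\mu_c-1}$ is isotropic, $G_x$-stable, and of dimension $c$. The type of $x$ on $I^\perp/I$ is obtained by deleting the two columns. Take $P$ to be the stabilizer of $I$. The dimension condition follows from \eqref{dimension}.
\end{proof}

Let $E$ be a complex quadratic space, and let $\HH$ be the hyperbolic plane. For even $r$, put
\[
    M_r(E)=\{x\in\so(E):x^2=0,\ \rk x=r\}.
\]
The stabilizer in $\Or(E\perp\HH)$ of a nonzero isotropic vector of $\HH$ is $\Or(E)\ltimes E$.

\begin{lemma}\label{step}
Let $E=E'\perp\HH$, let $K=\Or(E')\ltimes E'\subset\Or(E)$, and let $r\ge2$. Then $M_r(E\perp\HH)$ contains
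\[
    \Ind_{K\ltimes E}^{\Or(E)\ltimes E}M_{r-2}(E')
\]
as an invariant open subset. Here $E'$ and $E$ act trivially on $M_{r-2}(E')$, with zero and constant moment maps, respectively.
\end{lemma}
\begin{proof}
Let $u,u^*$ and $b,b^*$ be hyperbolic bases of the two planes, where $K$ fixes $u$ and $\Or(E)\ltimes E$ fixes $b$. The moment map of the vector group $E$ sends $x$ to the class of $xb$ in $b^\perp/b=E$. This class is isotropic, and the nonzero isotropic vectors form the orbit $\Or(E)/K$. The preimage of this orbit is induced from the reduction by $E$ at $u$. We compute that reduction.

Let $xb\equiv u$. The plane $x\langle b,u^*\rangle$ is isotropic and dual to $\langle b,u^*\rangle$. An element of $E$, unique modulo $\C u$, moves it to $\langle u,b^*\rangle$. After this move, $x-u\wedge b^*$ kills $u,u^*,b,b^*$. Hence
\[
    x=u\wedge b^*+x',\qquad x'\in M_{r-2}(E').
\]
So the reduction is $M_{r-2}(E')$. The moment map of $E'$ vanishes on it, because $xu=0$.
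\end{proof}

\begin{proposition}\label{positive}
Let $\lambda$ have distinct columns and satisfy condition (3) of Theorem~\ref{main}. Then $\OO_\lambda$ has Darboux coordinates.
\end{proposition}
\begin{proof}
We use the following classical fact. If $W$ is a quadratic space and $j\ge\dim W$, then $\Or(W)$ acts generically freely on $W^j$. The quotient is rational, being birational to the variety of symmetric $j\times j$ matrices of rank $\dim W$.

Let $V=\C^N$, and put $r_s=\rk x^s$ for $x\in\OO_\lambda$. Kraft and Procesi \cite[\S5]{KP} consider chains of linear maps $V\to V_1\to V_2\to\cdots$, where $\dim V_s=r_s$ and the spaces are alternately orthogonal and symplectic. The product of the isometry groups of $V_1,V_2,\ldots$ acts on the chains. They show that the chains of surjections are dense in the zero fiber of its moment map. These chains form a principal bundle over $\OO_\lambda$.

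For $\symp_N$ and $\ell\le2$, only the quadratic space $W=V_1$ occurs. The space of chains is $T^*(W^{N/2})$, and $\dim W\le N/2$. So $\OO_\lambda\sim T^*(W^{N/2}/\Or(W))$.

Now let $\g=\so_N$. Put $W=V_2$ and $\Delta=c_1-c_2-c_3+c_4$, where $c_s=0$ for $s>\ell$. We may assume that $\ell\ge2$. The numbers $r_1,r_3$ are even, and
\begin{equation}\label{ranks}
    N=2r_1-2r_3+\Delta,\qquad\tfrac12(r_1+r_3)>\dim W.
\end{equation}
Reduce first by $\Sp(V_1)\times\Sp(V_3)$. It follows that $\OO_\lambda$ is birationally the reduction by $\Or(W)$ of any invariant open subset of
\[
    M=M_{r_1}(V\perp W)\times M_{r_3}(W)
\]
that meets the zero fiber.

In Lemma~\ref{step}, the group $\Gm\ltimes E'$ opposite to $K$ has a free open orbit on $\Or(E)/K$. So $M_r(E'\perp\HH\perp\HH)$ contains $T^*(\Gm\times E')\times M_{r-2}(E')$ as an $\Or(E')$-invariant open subset. Apply this $j=\min(r_1/2,\lfloor N/4\rfloor)$ times, with hyperbolic planes in $V$. We may then replace $M$ by
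\[
    T^*(B\times W^j)\times M_r(V'\perp W)\times M_{r_3}(W),
    \qquad r=r_1-2j,\quad\dim V'=N-4j.
\]
Here $B$ is a rational variety with trivial action. There are three cases.

\emph{Case 1: $r_3=0$ and $\Delta\ge0$.} Then $r=0$ and $j>\dim W$. So $\OO_\lambda\sim T^*(B\times W^j/\Or(W))$.

\emph{Case 2: $r_3=0$ and $\Delta=-1$.} Then $r=2$, $\dim V'=3$, and $j\ge\dim W$. By Lemma~\ref{step}, $M_2(V'\perp W)$ contains the cotangent bundle of the punctured isotropic cone of $W\perp\C$. This cone contains $\Gm\times\Or(W)/\Or(W')$ as an open subset, where $W'$ is a nondegenerate hyperplane. So $\OO_\lambda\sim T^*(B\times\Gm\times W^j/\Or(W'))$, and the base is rational.

\emph{Case 3: $\Delta=-2$, or $r_3>0$ and $\Delta=2$.} Then $V'=\HH$ and $r\in\{r_3,r_3+2\}$. Write $W=W^{(1)}\perp\HH$. By Lemma~\ref{step}, the product $M_r(W\perp\HH)\times M_{r_3}(W)$ contains the open subset
\[
    \Ind_{\Or(W^{(1)})\ltimes W^{(1)}}^{\Or(W)}\bigl(M_{r_3}(W^{(1)}\perp\HH)\times M_{r-2}(W^{(1)})\bigr).
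\]
The inner product has the same shape, with the two factors exchanged. So we can repeat the step. After $d=(r+r_3)/2$ steps, both factors are points. We obtain a variety induced from a character of the Lie algebra of
\[
    H=\bigl(\cdots(\Or(W^{(d)})\ltimes W^{(d)})\ltimes\cdots\bigr)\ltimes W^{(1)},
    \qquad W^{(s-1)}=W^{(s)}\perp\HH.
\]
It remains to reduce $T^*(B\times W^j)$ by $H$ at a character.

A unique element of the group $W^{(1)}$ removes the $W^{(1)}$-component of a general vector of $W$. So this group acts generically freely on $W^j$, and the quotient is $\Or(W^{(1)})$-equivariantly birational to $\A^{2j}\times(W^{(1)})^{j-1}$. Repeating this leaves the action of $\Or(W^{(d)})$ on $(W^{(d)})^{j-d}$. By \eqref{ranks}, $j+d>\dim W$, so $j-d>\dim W^{(d)}$. Thus $H$ acts generically freely on $W^j$, with rational quotient. The reduction is therefore birationally a twisted cotangent bundle of a rational variety. Its form is exact, so Lemma~\ref{criterion} removes the twist.
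\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{core} and Proposition~\ref{positive} show that (3) implies (2), and (2) implies (1). Suppose that (3) fails, and let $\lambda$ be the core. By Lemma~\ref{core} and Proposition~\ref{cancel}, it suffices to show that $\OO_\lambda$ is not birationally cotangent. By Proposition~\ref{slice}, it suffices to find one slice in Lemma~\ref{table} that is not.

For $\symp_N$, we have $\ell\ge3$. Use row (a) with $\psi_2=\varphi$ generic of dimension $m_2+4\ge5$, and apply Proposition~\ref{onefactor}.

For $\so_N$, we must also satisfy \eqref{split}. Let $\varepsilon\in\{0,1\}$ be the parity of $N$, and put
\[
    \Delta=m_1-m_3=c_1-c_2-c_3+c_4,\qquad b=\varepsilon+m_5+m_7+\cdots.
\]
Then $\Delta\equiv b\pmod2$. We choose the symmetric forms diagonal, together with an auxiliary form $\psi_0$ of dimension $\varepsilon$. Since $-1$ is a square, \eqref{split} holds whenever the entries of $\psi_0\perp\psi_1\perp\psi_3\perp\cdots$ occur in equal pairs. The total number of entries is even. All entries not specified below are equal to $1$.

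Suppose that $\ell=3$. Then $\Delta\le-3$, so $m_3+\varepsilon\ge m_1+4$. Use row (b) with $\psi_1=\varphi$, and repeat its entries in $\psi_0\perp\psi_3$. Proposition~\ref{onefactor} applies.

Suppose that $\ell\ge4$ and $|\Delta|+b\ge4$. Use row (b) if $m_1\le m_3$, and row (c) otherwise. The form that defines $Y$ has dimension $\min(m_1,m_3)+4$, and we take it to be $\varphi$. The other symmetric forms have total dimension $\max(m_1,m_3)+b$, which is enough to repeat its entries. Again Proposition~\ref{onefactor} applies.

Suppose that $\ell\ge4$ and $|\Delta|\le1$. Use row (d) or (e), according to $m_2$. If $\Delta=0$, take $\psi_1=\psi_3=\varphi$. If $|\Delta|=1$, take these two forms to be $\varphi$ and $\varphi\perp\langle t\rangle$. In that case $b\ge1$, so we can repeat the entry $t$ in another form. Proposition~\ref{twofactors} applies.

The only case left is $\ell\ge4$, $|\Delta|=2$, and $b=0$. Then $m_5=0$, so $\ell=4$ and (3) holds.
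\end{proof}

\begin{theorem}\label{exceptional}
The nilpotent orbits $A_2+\widetilde A_1$ in $F_4$ and $2A_3$ in $E_8$ are not birationally cotangent.
\end{theorem}
\begin{proof}
We take the slices at the orbits $A_2$ and $D_4(a_1)+A_2$, respectively. By \cite{FJLS}, both degenerations have type $a_2$. In particular, the slice $Y$ is geometrically irreducible of dimension $4$. The two smaller orbits are represented by the general elements of $\g_2$ in the gradings with
\[
    (\g_0,\g_2)=(\symp_6\oplus\C,\ \Lambda^3_0\C^6),\qquad(\g_0,\g_2)=(\mathfrak{gl}_8,\ \Lambda^3\C^8).
\]

Let $k=\C(t_1,t_2,t_3)$, and let $H$ be the hermitian form $\langle1,t_2,t_3\rangle$ over $k(\sqrt{t_1})$. For $F_4$, use the imaginary part of $H$ as the symplectic form on $k^6$, and let $e$ be the real part of the determinant $3$-form. For $E_8$, let $e$ be the Cartan $3$-form of $\mathfrak{su}(H)$. In both cases $e\in\g_2(k)$ lies in the open orbit, and its triple has centralizer $\mathfrak c=\mathfrak{su}(H)$.

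The centralizer of $\mathfrak c$ has type $A_2$ or $A_1$, and $e$ is regular in it. So the fixed locus of $\mathfrak c$ in $S$ has dimension at most $2$, and the moment map $Y\to\mathfrak c$ is nonzero. Its image is an invariant cone of dimension at most $4$. Hence a dense open subset of $Y$ covers the minimal orbit of $\mathfrak c$. That orbit is geometrically simply connected, so it is birational to $Y$.

The minimal orbit has a point over $K\supset k$ exactly when the trace form $\langle1,t_1\rangle\otimes\langle1,t_2,t_3\rangle$ is isotropic over $K$. Let $Q$ be the quadric of a five-dimensional subform. Both forms are neighbors of the same anisotropic $3$-fold Pfister form, so the condition is equivalent to $Q(K)\ne\emptyset$. The subform has Witt index $1$ over $k(Q)$ by \cite{Hoffmann}. Thus Theorem~\ref{karpenko} applies to $Q$ with $i=1$.

Suppose that $k(Y)=F(p_1,p_2)$. Then $Q$ has an $F$-point. Since $Y$ is birational to a variety with a smooth $k(Q)$-point, $F$ has a place to $k(Q)$. Specializing gives a $k(Q)$-point of $Q$ of transcendence degree at most $2$. But $\dim Q=3$, which contradicts Theorem~\ref{karpenko}. Now apply Proposition~\ref{slice}.
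\end{proof}

\begin{theorem}\label{quantum}
Let $\OO$ be a nilpotent orbit that is not birationally cotangent. Let $\mathcal A$ be a filtered quantization of $\C[\OO]$, so that $\gr\mathcal A=\C[\OO]$ as graded Poisson algebras. Then the skew field $\Frac\mathcal A$ is not $\C$-isomorphic to $\Frac\mathcal D(X)$ for any smooth affine variety $X$. In particular, it is not a Weyl skew field.
\end{theorem}
\begin{proof}
Suppose that the two skew fields are equal. Put $\dim\OO=2n$, $\dim X=d$, and $F=\C(X)$. The filtration of $\mathcal A$ and the order filtration both extend to the skew field. They give multiplicative symbol maps with values in $\C(\OO)$ and $\C(T^*X)$.

The order symbols of elements of $\mathcal A$ generate $\C(T^*X)$. Choose $2d$ elements of $\mathcal A$ with algebraically independent order symbols. Their ordered monomials are linearly independent. Hence $2d\le\operatorname{GKdim}\mathcal A=2n$.

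Now write $\bar a\in\C(\OO)$ for the other symbol. The symbols of $\mathcal D(F)$ span an algebra $\bar A$ with fraction field $\C(\OO)$. Suppose that $a_1,\ldots,a_s\in\mathcal D(F)$ have symbols algebraically independent over $\C(\bar F)$. Then their ordered monomials are left linearly independent over $F$. The operators of order at most $j$ form an $F$-space of dimension $O(j^d)$, so $s\le d\le n$. Hence $\bar F$ contains $n$ algebraically independent elements.

The bracket $\{\bar a,\bar b\}$ is either zero or the symbol of $[a,b]$. So these elements Poisson commute and act locally nilpotently on $\bar A$. By Lemma~\ref{criterion}, $\OO$ is birationally cotangent, contrary to the hypothesis.
\end{proof}

\end{document}
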